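\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\AA{{\mathbb A}}
\def\calX{{\mathcal X}}
\def\calY{{\mathcal Y}}
\def\hS{{\widehat S}}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newenvironment{corollary}
{\smallskip\noindent{\bf Corollary\/}.}{\smallskip\par}
\newenvironment{remark}
{\smallskip\noindent{\bf Remark\/}.}{\smallskip\par}
\newenvironment{proof}
{\noindent{\bf Proof\/}.}{{ $\square$}\smallskip\par}

\title{Level of a tensor product of real algebras
\footnote{Math. Subject Class.: 11E25, 14P99, 55M20, 55P60. Keywords:
sums of squares, level of a ring, tensor product, free involution, nullification.}}
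\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The level of a commutative ring is the least number of squares whose sum is $-1$.
We show that the level of a tensor product of two finitely generated real algebras need not grow
with the levels of the factors: the factors can have any prescribed finite levels while $-1$ is a sum
of five squares in the product. The best possible constant in this statement is $3$, $4$ or $5$.
We also show that fields behave differently: the free compositum of two extensions of $\R$ of
level at least $2^n$ has level at least $n/2+1$.
\end{abstract}

\section{Introduction}\label{sec:Intro}
The level $s(A)$ of a commutative ring $A$ is the least $s$ such that $-1$ is a sum of $s$ squares
in $A$ (and is infinite if there is no such $s$). By a theorem of A.~Pfister, a finite level of a field
is a power of $2$: see \cite{Lam}. Z.D.~Dai, T.Y.~Lam and C.K.~Peng deduced from the Borsuk--Ulam theorem
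that the algebra
\begin{equation}\label{eq:generic}
A_n=\R[x_1,\ldots,x_n]/(1+x_1^2+\ldots+x_n^2)
\end{equation}
has level $n$ \cite{DLP}. The resulting correspondence between real algebras and spaces with
involutions was developed in \cite{DL}.

For commutative $\R$-algebras $A$ and $B$ one has
\begin{equation}\label{eq:min}
s(A\otimes_\R B)\le\min\{s(A),s(B)\}.
\end{equation}
The problem considered in this paper is whether (\ref{eq:min}) is an equality and, in a weak form,
whether its left hand side must tend to infinity together with the right hand side.
(The ground field matters: the fields $\R(\sqrt t)$ and $\R(\sqrt{-t})$ have infinite level, but their
tensor product over $\R(t)$ has level $1$.)

The corresponding problem for spaces concerns the index of a product of two free involutions. It was raised
by T.~Matsushita \cite{Mat} and M.~Wrochna \cite{Wro} in connection with Hedetniemi's conjecture on graph
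colourings, which was later disproved by Y.~Shitov \cite{Shi}. Its weak form for actions of finite groups
is studied in \cite{Dan}, where the case of the group of order two is left open. The algebraic problem
has an additional difficulty. A tensor product of algebras of functions contains only finite sums of
functions with separated variables, and the identity $-1=\sum f_j^2$ has to hold in it exactly.

Here we give a negative answer to both forms of the problem. For all positive integers $m$ and $n$ we construct
finitely generated $\R$-algebras $A$ and $B$ with $s(A)=m$, $s(B)=n$ and $s(A\otimes_\R B)\le5$
(Section~\ref{sec:Affine}). We show that $5$ cannot be replaced by $2$. We do not know whether it can be
replaced by $3$ or $4$. For fields we prove that the weak form of the problem has a positive answer
(Section~\ref{sec:Fields}).

The examples come from piecewise polynomial functions on finite complexes. The number $5$ is obtained from
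the low-dimensional $\AA^1$-homotopy groups of a quadric (\cite{Morel}, \cite{AF}). The lower bounds
for the levels of the two factors have different origins: one comes from Miller's theorem \cite{Miller} and
the other one from complex $K$-theory. To separate these two obstructions we use the nullification functors of
A.K.~Bousfield and E.~Dror Farjoun (\cite{Bou}, \cite{Far}).

\section{Levels of algebras and indices of involutions}\label{sec:Index}
All algebras are commutative and unital, and tensor products are taken over $\R$ unless indicated otherwise.
Let $G=\{1,\tau\}$ be the group of order two. It acts on spheres by the antipodal map and on products and
joins diagonally. The {\em index} $\ind X$ of a $G$-space $X$ is the least $n$ for which there exists an
equivariant map $X\to S^n$. A continuous function $f:X\to\C$ will be called {\em real} if
$f(\tau x)=\overline{f(x)}$. Real functions form an $\R$-algebra.

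\begin{lemma}\label{lemma:DLP} (see \cite{DLP})
If an $\R$-algebra $A$ has a homomorphism to the algebra of real functions on a non-empty $G$-space $X$, then
$s(A)\ge\ind X+1$.
\end{lemma}

\begin{proof}
Let $f_1^2+\ldots+f_s^2=-1$, where $f_j$ are real functions. The map
$({\rm Im}\,f_1,\ldots,{\rm Im}\,f_s):X\to\R^s$ has no zeros and changes its sign under $\tau$.
Thus it defines an equivariant map $X\to S^{s-1}$.
\end{proof}

\begin{definition}
Let $X$ be a finite simplicial complex with a simplicial involution without fixed points on its geometric
realization. By $A(X)$ we denote the algebra of real functions on $X$ whose restriction to each closed simplex
is a polynomial in the barycentric coordinates.
\end{definition}

The algebra $A(X)$ depends on the triangulation. Its complexification $\C[X]$ consists of all complex functions which
are polynomial on each simplex. It is a submodule of the finitely generated module $\prod_\sigma\C[\sigma]$ over the
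ring of polynomials in the barycentric coordinates of $X$. Therefore $\C[X]$ and $A(X)$ are finitely generated algebras.
They are obviously reduced.

The subspace $\C[X]\subset\prod_\sigma\C[\sigma]$ is the kernel of a linear map, which expresses the agreement of
polynomials on common faces. Tensor products over a field are exact. Hence $A(X)\otimes A(Y)$ is the algebra of
all real functions on $X\times Y$ which are polynomial on each product of two simplices.

\begin{proposition}\label{prop:product}
Let $X$, $Y$ and $Z$ be finite simplicial complexes with free involutions, and assume that there exists a continuous
equivariant map $f:X\times Y\to Z$. Then, for sufficiently fine barycentric subdivisions $X'$ and $Y'$ of $X$ and $Y$, one has
$$
s\left(A(X')\otimes A(Y')\right)\le s(A(Z)).
$$
\end{proposition}

\begin{proof}
Choose the subdivisions so fine that, for all vertices $v\in X'$ and $w\in Y'$, the map $f$ sends the product of the open
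stars of $v$ and $w$ into the open star of a vertex $c(v,w)$ of $Z$. The group $G$ acts freely on the pairs $(v,w)$, so we can
assume that $c(\tau v,\tau w)=\tau c(v,w)$. Let $\sigma\subset X'$ and $\rho\subset Y'$ be simplices. The image of an interior point of
$\sigma\times\rho$ lies in the open stars of all the vertices $c(v,w)$ with $v\in\sigma$, $w\in\rho$. Therefore these vertices
span a simplex of $Z$. The formula
$$
\Big(\sum_v a_v v,\ \sum_w b_w w\Big)\mapsto\sum_{v,w}a_vb_w\,c(v,w)
$$
thus defines an equivariant map $X'\times Y'\to Z$ which sends each product of simplices polynomially into a simplex.
It induces a homomorphism $A(Z)\to A(X')\otimes A(Y')$.
\end{proof}

\section{Polynomial simplices on the four-dimensional quadric}\label{sec:Quadric}
For a complex affine variety $V$, let $\Sing V$ be the simplicial set whose $n$-simplices are the polynomial maps from the
affine space $\{t_0+\ldots+t_n=1\}$ to $V$. Let $Q$ be the quadric
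$$
x_1^2+x_2^2+x_3^2+x_4^2+x_5^2=-1.
$$
The group $G$ acts on $\Sing Q$ by the complex conjugation of the coefficients.

We use the following known facts. In them $K_n^M(\C)$ is the Milnor $K$-group. It coincides with the Milnor--Witt $K$-group
of $\C$ for $n\ge1$, and it is uniquely divisible for $n\ge2$ \cite{BT}.
\begin{enumerate}
\item[(Q1)] For $n\ge1$, the variety $V_n=Sp_{2n}/Sp_{2n-2}$ is an affine quadric which is $\AA^1$-equivalent to
$\AA^{2n}\setminus0$. One has $\pi_i\Sing V_n=0$ for $i<2n-1$ and $\pi_{2n-1}\Sing V_n=K^M_{2n}(\C)$.
(This is the computation of the first $\AA^1$-homotopy sheaves of $\AA^{2n}\setminus0$ in \cite{Morel}, together with the
theorem from \cite{AHW} that $\Sing V_n$ computes their sections.)
\item[(Q2)] The group $\pi_2\Sing Sp_\infty$ is the symplectic $K$-group $\pi_3BSp(\C)^+$ (see \cite{AF}). The homotopy groups of
$BSp(\C)^+$ with finite coefficients coincide with those of the topological classifying space $BSp$ \cite{Kar}.
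Since $BSp$ is $3$-connected, the group $\pi_2\Sing Sp_\infty$ is $2$-divisible.
\end{enumerate}

\begin{lemma}\label{lemma:groups}
The simplicial set $\Sing Q$ is a simply connected Kan complex. The group $\pi_2\Sing Q$ is uniquely $2$-divisible and the group
$\pi_3\Sing Q$ is $2$-divisible.
\end{lemma}

\begin{proof}
Over $\C$ one has $Q\cong Sp_4/(Sp_2\times Sp_2)$. By the Quillen--Suslin theorem, principal $Sp_2$-bundles over an affine space are
trivial. Therefore $\Sing Q$ and $\Sing V_2$ are the quotients of the simplicial group $\Sing Sp_4$ by the corresponding simplicial
subgroups. In particular they are Kan complexes, and there are fibrations
$$
\Sing Sp_2\to\Sing V_2\to\Sing Q,\qquad \Sing Sp_2\to\Sing Sp_4\to\Sing V_2.
$$
Note that $Sp_2=V_1$. The first fibration and (Q1) show that $\Sing Q$ is simply connected and that $\pi_2\Sing Q\cong K_2^M(\C)$.
The two fibrations also give exact sequences
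\begin{gather*}
K_4^M(\C)\to\pi_3\Sing Q\to\pi_2\Sing Sp_2\to0,\\
K_4^M(\C)\to\pi_2\Sing Sp_2\to\pi_2\Sing Sp_4\to0.
\end{gather*}
For $n\ge3$ the base of the analogous fibration $\Sing Sp_{2n-2}\to\Sing Sp_{2n}\to\Sing V_n$ (see \cite{AHW}) is $4$-connected.
Hence $\pi_2\Sing Sp_4=\pi_2\Sing Sp_\infty$, and this group is $2$-divisible by (Q2). It remains to note that quotients and extensions of
$2$-divisible Abelian groups are $2$-divisible.
\end{proof}

Let $M$ be the connected double covering of the complex $S^1\cup_4e^2$, where the cell is attached by a map of degree $4$.
It is a free $G$-complex with $\pi_1(M/G)=\Z/4$. One has $M=S^1\cup e\cup\tau e$, where each of the two cells is attached by a map of
degree $2$. From now on $Z$ denotes the join
\begin{equation}\label{eq:Z}
Z=M*S^1=(M*S^0)*S^0.
\end{equation}
It is a simply connected free $G$-complex of dimension $4$. We endow it with the barycentric subdivision of an invariant triangulation.

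\begin{proposition}\label{prop:five}
One has $s(A(Z))\le5$.
\end{proposition}

\begin{proof}
Let $T$ be the geometric realization of $\Sing Q$. First we construct an equivariant map $S^3\to T$. Since $T$ is simply connected,
there exists an equivariant map $S^2\to T$. The antipodal map of $S^2$ has degree $-1$, so the class $x\in\pi_2T$ of this map satisfies
$\tau_*x=-x$. If one changes the map on the upper hemisphere by an element $y\in\pi_2T$ and symmetrically on the lower one, then $x$ is replaced
by $x+y-\tau_*y$. For $y=-x/2$ this is zero, by the uniqueness of the division by $2$. The new map extends over the upper hemisphere of $S^3$
and, by symmetry, over the lower one. We get an equivariant map $g:S^3\to T$.

Let $D$ and $\tau D$ be the hemispheres of $S^2$, oriented so that the boundary of each of them is the positively oriented equator.
Define an equivariant map $\varphi:M\to S^2$ which identifies $S^1\subset M$ with the equator and sends the cell $e$ to the chain $D+\tau D$.
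The group $H_2(M;\Z)$ is generated by $e-\tau e$, and $\varphi_*(e-\tau e)=0$. Thus the class of $\varphi$ in $H^2(M;\Z)\cong\Z\oplus\Z/2$ is killed
by $2$. By the Hopf theorem, the composition of $\varphi$ with a self-map of $S^2$ of degree $2$ is null-homotopic.

By Lemma~\ref{lemma:groups}, the map $g$ factors, up to a non-equivariant homotopy, through a self-map of $S^3$ of degree $2$.
Therefore the equivariant map
$$
g\circ(\varphi*{\rm id}):M*S^0\to S^2*S^0=S^3\to T
$$
is null-homotopic as a map of spaces. It extends over one of the two cones constituting $(M*S^0)*S^0$ and, by symmetry, over the other one.
This gives an equivariant map $Z\to T$.

The vertices of each simplex of a barycentric subdivision are naturally ordered, and $\tau$ preserves these orders. Thus $Z$ is a simplicial set with a free
$G$-action. Since $\Sing Q$ is a Kan complex, the map $Z\to T$ is equivariantly homotopic to the realization of an equivariant simplicial map
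$Z\to\Sing Q$. Such a map is a collection of five real functions on $Z$, polynomial on each simplex, whose squares sum to $-1$.
\end{proof}

\section{Nullification and acyclic spaces}\label{sec:Null}
In this section and in the next one spaces are replaced by weakly equivalent CW-complexes when necessary, and fibres are homotopy fibres.
By $T\langle n\rangle$ we denote the $n$-connected cover of the base point component of a space $T$.

Let $W$ be a connected finite complex with a base point. A space $T$ is {\em $W$-null} if the space $\Map_*(W,T)$ of pointed maps is weakly contractible
for any base point of $T$. There exist a functor $P_W$ with values in $W$-null spaces and a natural map $\eta:T\to P_WT$ such that, up to homotopy,
$P_WT$ is obtained from $T$ by successively attaching cones over the suspensions $\Sigma^iW$, $i\ge0$. For a connected space $T$ it has the following
properties (\cite{Bou}, \cite{Far}).
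\begin{enumerate}
\item[(N1)] If $\Phi$ is the fibre of $\eta$, then $P_W\Phi$ is contractible.
\item[(N2)] One has $P_W\Omega T\simeq\Omega P_{\Sigma W}T$.
\item[(N3)] Let $W$ be the suspension of a simply connected finite complex whose reduced homology is a non-zero $2$-group. Then the fibre of
$P_{\Sigma W}T\to P_WT$ is an Eilenberg--MacLane space \cite[Theorem 7.2]{Bou}.
\end{enumerate}

Let $C=S^k\cup_2e^{k+1}$. For large $k$ there exists a map $\Sigma^8C\to C$ which induces an isomorphism in complex $K$-theory \cite{Adams}.
We fix such a map with $k\ge4$, and from now on $W$ is the suspension of its mapping cone. Let us call a non-empty space {\em $K$-acyclic} if its reduced
$K$-theory with coefficients in $\Z/2$ vanishes. (One can use here either homology or cohomology.) The complex $W$ is $4$-connected, $K$-acyclic and rationally
acyclic. Therefore $\eta$ induces isomorphisms on $\pi_i$ for $i\le3$, in $K$-theory with coefficients in $\Z/2$, and in rational homology.

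A map with $K$-acyclic fibres induces an isomorphism in $K$-theory with coefficients in $\Z/2^r$ for all $r$. The Eilenberg--MacLane spaces $K(\pi,n)$ with
$n\ge3$ are $K$-acyclic \cite{AH}.

\begin{definition}
A space $T$ is {\em $K$-small} if $T\langle3\rangle$ is $K$-acyclic for any base point of $T$.
\end{definition}

The fibre of the map $T\langle n+1\rangle\to T\langle n\rangle$ is $K(\pi_{n+1}T,n)$. Hence in this definition $3$ can be replaced by any $n\ge3$.
In particular a space whose homotopy groups vanish in large degrees is $K$-small.

We shall use the following observation twice. Let $T\to T'$ be a pointed map with the fibre $\Phi$, and let $D$ be the fibre of the induced map
$T\langle3\rangle\to T'\langle3\rangle$. Then $D$ is $2$-connected, and $D\to\Phi$ is an isomorphism on $\pi_i$ for $i\ge4$. Thus there is a fibration
\begin{equation}\label{eq:cover}
\Phi\langle3\rangle\to D\to K(\pi_3D,3).
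\end{equation}
It shows that, if the base and all the fibres of a fibration are $K$-small, then so is its total space.

\begin{proposition}\label{prop:Ksmall}
Let $T$ be a simply connected space, let $\Phi$ be the fibre of $T\to P_WT$, and let $X$ be a finite complex. Then the space $\Map(X,\Phi)$ is $K$-small,
and the fundamental group of each of its components is a torsion group.
\end{proposition}

\begin{proof}
By (N1) and (N3), for each $j\ge0$ the space $P_{\Sigma^jW}\Phi$ has only finitely many non-trivial homotopy groups. By (N2) the same holds for
$P_W\Omega^j\Phi$. So the latter space is $K$-small. By (N1), the functor $P_W$ makes any fibre of the map $\Omega^j\Phi\to P_W\Omega^j\Phi$ contractible.
Such a fibre is therefore $3$-connected and $K$-acyclic, and so it is $K$-small. Hence $\Omega^j\Phi$ is $K$-small. The homotopy groups of $\Phi$ are torsion groups
because $T\to P_WT$ is a rational homology equivalence of simply connected spaces.

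If $X$ is obtained from $X'$ by attaching a $j$-cell, then each non-empty fibre of the restriction map $\Map(X,\Phi)\to\Map(X',\Phi)$ is equivalent to
$\Omega^j\Phi$. Both statements follow by induction on the number of cells.
\end{proof}

Fix $N\ge2$, and let $\hS$ be the Bousfield--Kan $2$-completion of the sphere $S^N$ \cite{BK}. The map $S^N\to\hS$ is an isomorphism in homology mod $2$, and the functor
$\Map(\cdot,\hS)$ sends such isomorphisms to weak equivalences. The space $\hS$ is the homotopy limit of a tower of connected spaces $\hS_n$ with finite homotopy
groups. The construction is functorial, so all these spaces carry $G$-actions and all these maps are equivariant.

\begin{definition}
A connected space $T$ is {\em $\hS$-acyclic} if the inclusion of the constant maps $\hS\to\Map(T,\hS)$ is a weak equivalence.
\end{definition}

We need two known facts about this notion.
\begin{enumerate}
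\item[(M1)] If a map $T\to T'$ of connected spaces has an $\hS$-acyclic fibre, then $\Map(T',\hS)\to\Map(T,\hS)$ is a weak equivalence (the Zabrodsky lemma, see \cite{Miller}).
\item[(M2)] A connected infinite loop space whose fundamental group is a torsion group is $\hS$-acyclic. This is McGibbon's consequence \cite{McG} of Miller's theorem.
It applies, in particular, to $K(\Z/2,1)$ and to $K(\pi,n)$ with $n\ge2$.
\end{enumerate}

\begin{proposition}\label{prop:acyclic}
A connected $W$-null space $T$ whose fundamental group has order at most two is $\hS$-acyclic.
\end{proposition}

\begin{proof}
The cofibration $\Sigma^9C\to\Sigma C\to W$ shows that
$$
\Map_*(\Sigma^2C,T)\simeq\Map_*(\Sigma^{10}C,T)=\Omega^8\Map_*(\Sigma^2C,T).
$$
Thus $\Map_*(\Sigma^2C,T)$ is an infinite loop space. It is the fibre of the self-map of $\Omega^{k+2}T$ induced by a map $S^{k+2}\to S^{k+2}$ of degree $2$.
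Let $d$ be the corresponding self-map of $H=(\Omega^{k+2}T)\langle3\rangle$. By (\ref{eq:cover}), (M1) and (M2), the fibre of $d$ is $\hS$-acyclic. Therefore $d$ induces a
weak self-equivalence of $\Map(H,\hS)$, and
$$
\Map(H,\hS)\simeq\Map(H_\infty,\hS),
$$
where $H_\infty$ is the mapping telescope of $d$. The space $H_\infty$ is simply connected and its homotopy groups are uniquely $2$-divisible. So it has the homology
of a point mod $2$. This shows that $H$ is $\hS$-acyclic.

One has $H\simeq\Omega^{k+2}(T\langle k+5\rangle)$. Applying (M1) to $k+2$ path fibrations, we see that $T\langle k+5\rangle$ is $\hS$-acyclic. Now the statement follows from
(M1) and (M2) applied to the fibrations $T\langle j\rangle\to T\langle j-1\rangle\to K(\pi_jT,j)$ for $j=k+5,\ldots,1$.
\end{proof}

\section{Mapping spaces with involutions}\label{sec:Mapping}
Let $Z$ be the complex (\ref{eq:Z}) and let $E=P_WZ$. By functoriality $G$ acts on $E$, and the map $\eta:Z\to E$ is equivariant. The space $E$ has the homotopy
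type of a countable complex, since $Z$ and $W$ are finite. We regard the circle $S^1\subset Z=M*S^1$ also as the boundary of the unit disc $D^2\subset\C$.
For a $G$-space $T$, we denote by $T_{hG}=(T\times S^\infty)/G$ its Borel construction.

\begin{definition}
Let $\calX$ be the space of the maps $h:D^2\to E$ which coincide with $\eta$ on $S^1$, with the involution $(\tau h)(z)=\tau(h(-z))$.
\end{definition}

For a point $p\in M$, the cone $\{p\}*S^1\subset Z$ is a disc with the boundary $S^1$. The restriction of $\eta$ to it is a point of $\calX$. This defines an equivariant
map $M\to\calX$. In particular $\calX$ is not empty. Hence, as a space, it is equivalent to $\Omega^2E$, and so it is $W$-null.

\begin{proposition}\label{prop:X}
For any $N$ there exists a finite free $G$-complex $X$ with $\ind X>N$ and with an equivariant map $X\to\calX$.
\end{proposition}

\begin{proof}
We can assume that $N\ge2$. Take the component of $\calX_{hG}$ which contains the image of $M_{hG}$, and take its covering corresponding to the image of the group
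$\pi_1M_{hG}=\Z/4$. This image is mapped onto $G$. The covering has countable homotopy groups, so we can replace it by a countable CW-complex. Let $T$ be the double covering
of this complex induced from $\calX\times S^\infty\to\calX_{hG}$. Then $T$ is a connected free $G$-complex with an equivariant map to $\calX$, and $\pi_1T$ has order at most two.
Up to homotopy $T$ is a covering of a component of $\calX$. Since $W$ is simply connected, $T$ is $W$-null. By Proposition~\ref{prop:acyclic} it is $\hS$-acyclic.

Write $T$ as the union of finite invariant subcomplexes $T_1\subset T_2\subset\ldots$, and assume that $\ind T_n\le N$ for all $n$. Then the sets
$\pi_0\Map_G(T_n,\hS_n)$ of homotopy classes of equivariant maps are not empty. They are finite because the homotopy groups of $\hS_n$ are finite. Hence their inverse
limit is not empty, and therefore the space
$$
\Map_G(T,\hS)\simeq\mathop{\rm holim}_n\Map_G(T_n,\hS_n)
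$$
is not empty either. An equivariant map $T\to\hS$ is a fixed point of $G$ in $\Map(T,\hS)$. So the fibration $\Map(T,\hS)_{hG}\to\R P^\infty$ has a section.
The inclusion of the constant maps $\hS\to\Map(T,\hS)$ is equivariant and is a weak equivalence. It follows that the homomorphism
$$
H^*(\R P^\infty;\Z/2)\to H^*(\hS_{hG};\Z/2)\cong H^*(\R P^N;\Z/2)
$$
is injective, which is absurd. Thus one can take $X=T_n$ for some $n$.
\end{proof}

Let us fix a non-empty finite free $G$-complex $X$ and an equivariant map $X\to\calX$, $x\mapsto h_x$. The formula $\varepsilon(x)=h_x(0)$ defines an equivariant map
$\varepsilon:X\to E$.

\begin{definition}
Let $\calY$ be the space of the pairs $(f,H)$, where $f:X\to Z$ is a continuous map and $H:X\times[0,1]\to E$ is a homotopy from $\eta\circ f$ to $\varepsilon$. (Neither $f$ nor $H$
is assumed to be equivariant.) The involution on $\calY$ is given by
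$$
(\tau f)(x)=\tau(f(\tau x)),\qquad(\tau H)(x,t)=\tau(H(\tau x,t)).
$$
\end{definition}

The evaluation map
\begin{equation}\label{eq:evaluation}
X\times\calY\to Z,\qquad(x,(f,H))\mapsto f(x),
\end{equation}
is equivariant. For $z\in S^1$, put $f_z(x)=z$ and $H_z(x,t)=h_x((1-t)z)$. Since $h_{\tau x}(u)=\tau(h_x(-u))$, the map $z\mapsto(f_z,H_z)$ is an equivariant map $S^1\to\calY$.
In particular $\varepsilon$ is null-homotopic. The space $\calY$ is the fibre of $\Map(X,Z)\to\Map(X,E)$ over $\varepsilon$. Hence, as a space, it is equivalent to
$\Map(X,\Phi)$, where $\Phi$ is the fibre of $\eta:Z\to E$.

\begin{proposition}\label{prop:Y}
For any $N\ge1$ there exists a finite free $G$-complex $Y$ with $\ind Y>N$ and with an equivariant map $Y\to\calY$.
\end{proposition}

\begin{proof}
The component $\calY_0$ of $\calY$ which contains the image of $S^1$ is $G$-invariant. Put $U=(\calY_0)_{hG}$. The group $\pi_1U$ is an extension of $G$ by $\pi_1\calY_0$.
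By Proposition~\ref{prop:Ksmall} it is a torsion group, and the space $U\langle3\rangle\simeq\calY_0\langle3\rangle$ is $K$-acyclic. Choose an element $\gamma\in\pi_1U$ over $\tau$.
Replacing it by an odd power, we can assume that its order is a power of $2$.

Let $U_3$ be the third Postnikov section of $U$. For large $m$ the element $\gamma$ defines a map $K(\Z/2^m,1)\to K(\pi_1U,1)$. The successive obstructions to lifting it to $U_3$ lie
in $H^3(\Z/2^m;\pi_2U)$ and in $H^4(\Z/2^m;\pi_3U)$. The direct limits of these groups over $m$ are continuous cohomology groups of the group $\Z_2$ of $2$-adic integers with
coefficients in discrete modules. Such groups vanish in degrees greater than $2$. Therefore, after increasing $m$, we get a map $K(\Z/2^m,1)\to U_3$ which sends the generator to $\gamma$.

Let $U'\to K(\Z/2^m,1)$ be the pull-back of the fibration $U\to U_3$. Its fibre $U\langle3\rangle$ is $K$-acyclic. Hence, for all $r$,
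\begin{equation}\label{eq:Ktheory}
K^0(U';\Z/2^r)\cong K^0(K(\Z/2^m,1);\Z/2^r).
\end{equation}
Let $\xi$ denote the complex line bundle associated with the sign character of $G$, on any of these spaces. One has $\xi^2=1$, and so $(1-\xi)^N=2^{N-1}(1-\xi)$.
By Atiyah's theorem \cite{Atiyah}, the reduced group $\widetilde K^0(K(\Z/2^m,1))$ is $I\otimes_\Z\Z_2$, where $I$ is the augmentation ideal of the representation ring of $\Z/2^m$.
This is a free $\Z_2$-module of finite rank, and $1-\xi$ is a non-zero element of it. Thus, for large $r$, the class $(1-\xi)^N$ is not zero in the groups (\ref{eq:Ktheory}).

The homotopy groups of $U'$ are countable, so we can assume that $U'$ is a countable complex. The $K$-groups of its finite subcomplexes with coefficients in $\Z/2^r$ are finite.
By the Milnor exact sequence, $(1-\xi)^N$ is not zero on some finite subcomplex $U''$. Let $Y$ be the double covering of $U''$ induced from $\calY_0\times S^\infty\to U$.
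It has an equivariant map to $\calY$. An equivariant map $Y\to S^{2N-1}\subset\C^N$ would give a section of the bundle $\xi^{\oplus N}$ over $U''$ without zeros. Then the Euler
class $(1-\xi)^N$ of this bundle in $K^0(U'')$ would vanish. Hence $\ind Y\ge2N$.
\end{proof}

Propositions~\ref{prop:X} and~\ref{prop:Y} and the map (\ref{eq:evaluation}) give the following statement. (A finite free $G$-complex is equivariantly homotopy equivalent to a
simplicial one.)

\begin{theorem}\label{theo:spaces}
For any $N$ there exist finite simplicial complexes $X$ and $Y$ with free involutions such that $\ind X>N$, $\ind Y>N$, and $X\times Y$ has an equivariant map to $Z=M*S^1$.
\end{theorem}

\begin{remark}
Since $Z$ has dimension $4$, one gets $\ind(X\times Y)\le4$, so the topological problem mentioned in Section~\ref{sec:Intro} also has a negative answer. An equivariant map
to $S^4$ alone would not suffice for our bound on the level: the proof of Proposition~\ref{prop:five} uses the fact that the map $\varphi:M\to S^2$ has finite order.
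\end{remark}

\section{Tensor products of affine algebras}\label{sec:Affine}

\begin{theorem}\label{theo:main}
For any $N$ there exist reduced finitely generated $\R$-algebras $A$ and $B$ such that
$$
s(A)>N,\qquad s(B)>N,\qquad s(A\otimes B)\le5.
$$
\end{theorem}

\begin{proof}
Let $X$ and $Y$ be as in Theorem~\ref{theo:spaces}, with triangulations as fine as required in Proposition~\ref{prop:product}. Put $A=A(X)$ and $B=A(Y)$. The first two inequalities
follow from Lemma~\ref{lemma:DLP}. Propositions~\ref{prop:product} and~\ref{prop:five} give $s(A\otimes B)\le s(A(Z))\le5$.
\end{proof}

The levels of the factors can be prescribed with the help of the algebras (\ref{eq:generic}).

\begin{lemma}\label{lemma:exact}
If $n\ge1$ and $\ind X\ge n-1$, then $s(A(X)\otimes A_n)=n$.
\end{lemma}

\begin{proof}
The level is at most $n$, and we can assume that $n\ge2$. Sending $x_j$ to $\sqrt{-1}\,u_j$, where $u_j$ are the coordinates on $S^{n-1}$, we map $A(X)\otimes A_n$ to the algebra of
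real functions on $X\times S^{n-1}$. If the level is less than $n$, then Lemma~\ref{lemma:DLP} gives an equivariant map $f:X\times S^{n-1}\to S^{n-2}$.

Let us show by induction that in this case each skeleton $X^{(j)}$ has index at most $n-2$. This is clear for $j=0$. An equivariant map $X^{(j)}\to S^{n-2}$ extends to an equivariant map
$g:X^{(j+1)}\to S^{n-1}$, since the inclusion $S^{n-2}\subset S^{n-1}$ is null-homotopic. Then $x\mapsto f(x,g(x))$ is an equivariant map $X^{(j+1)}\to S^{n-2}$. Thus $\ind X\le n-2$,
a contradiction.
\end{proof}

Replacing the algebras in Theorem~\ref{theo:main} by $A(X)\otimes A_m$ and $A(Y)\otimes A_n$, we get the following.

\begin{corollary}
For all positive integers $m$ and $n$ there exist finitely generated $\R$-algebras $A$ and $B$ with $s(A)=m$, $s(B)=n$ and $s(A\otimes B)\le5$.
\end{corollary}

\begin{proposition}\label{prop:three}
If $s(A)\ge3$ and $s(B)\ge3$, then $s(A\otimes B)\ge3$.
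\end{proposition}

\begin{proof}
Assume that $s(A\otimes B)\le2$. Passing to subalgebras, we can assume that $A$ and $B$ are finitely generated. Factoring out nilpotents does not change the level, because $1+\nu$ is an
invertible square for a nilpotent $\nu$. The level of a finite direct product of algebras is the maximum of their levels. So we can also assume that $A$ and $B$ are reduced and have connected
spectra. Then $\Spec(A\otimes\C)$ is connected. Indeed, otherwise there is an idempotent $e\in A\otimes\C$ with $\bar e=1-e$, and the element $\sqrt{-1}\,(e-\bar e)\in A$ has square $-1$.
The same holds for $B$.

An algebra has level at most $2$ if and only if its complexification contains an element $u$ with $u\bar u=-1$. Take such an element for $A\otimes B$. It is an invertible function on the
product of two connected reduced complex varieties. By Rosenlicht's lemma, one has $u(x,y)u(x',y')=u(x,y')u(x',y)$ if the points $x,x'$ lie in one irreducible component and so do $y,y'$.
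Chains of components extend this equality to all points. Hence $u=a\otimes b$ with invertible $a\in A\otimes\C$ and $b\in B\otimes\C$. Then $a\bar a$ and $b\bar b$ are real constants whose product
is $-1$. One of them is negative, and the corresponding algebra has level at most $2$.
\end{proof}

\begin{remark}
The minimum of $s(A\otimes B)$ over all pairs with $s(A)>N$ and $s(B)>N$ is a non-decreasing function of $N$. By Theorem~\ref{theo:main} and Proposition~\ref{prop:three}, for large $N$ it is
a constant equal to $3$, $4$ or $5$. The algebras $A(X)$ and $A(Y)$ have zero divisors, and we do not know whether there are examples with smooth $A$ and $B$.
\end{remark}

\section{Tensor products of fields}\label{sec:Fields}
Let $F_1$ and $F_2$ be fields which contain $\R$ and do not contain $\sqrt{-1}$. Then $F_1\otimes F_2$ is an integral domain. Its field of fractions $F$ is the free compositum of $F_1$ and $F_2$.
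For a $G$-space $T$, let $w\in H^1(T_{hG};\Z/2)$ be the class of the double covering $T\times S^\infty\to T_{hG}$. The following fact is standard (cf. \cite{Mat}, \cite{Wro}).

\begin{lemma}\label{lemma:height}
If $w^n\ne0$ for $G$-spaces $T_1$ and $T_2$, then $w^n\ne0$ for $T_1\times T_2$.
\end{lemma}

\begin{proof}
Multiplying the spaces by $S^\infty$, we can assume that the actions are free. By the Smith exact sequence, $w^n\ne0$ for $T$ if and only if there exist singular chains $c_0,\ldots,c_n$ in $T$
with coefficients in $\Z/2$ such that $c_0$ has augmentation $1$ and $\partial c_j=(1+\tau)c_{j-1}$. Equivalently, there exists an equivariant chain map $C_*(S^n;\Z/2)\to C_*(T;\Z/2)$ preserving
the augmentation. The tensor product of two such maps, composed with the Alexander--Whitney diagonal of $S^n$ and with the Eilenberg--Zilber map, is a map of the same kind for $T_1\times T_2$.
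\end{proof}

\begin{theorem}\label{theo:fields}
If $s(F_1)\ge2^n$ and $s(F_2)\ge2^n$, where $n\ge1$, then
$$
s(F_1\otimes F_2)\ge s(F)\ge\frac n2+1.
$$
\end{theorem}

\begin{proof}
The first inequality is obvious. Let $s=s(F)$ be finite. Passing to finitely generated subfields, we can assume that $F_j$ is the field of rational functions on a smooth geometrically connected
real variety $U_j$. The Pfister form $x_1^2+\ldots+x_{2^n}^2$ is anisotropic over $F_j$. By the Arason--Pfister theorem (see \cite{Lam}), the symbol $\{-1,\ldots,-1\}$ is not zero in $K^M_n(F_j)/2$.
By Voevodsky's theorem \cite{Voe}, this group is isomorphic to $H^n(F_j;\Z/2)$. The \'etale cohomology of $U_j$ with coefficients in $\Z/2$ is the cohomology of $U_j(\C)_{hG}$, and the class of $-1$
corresponds to $w$ \cite{Cox}. Therefore $w^n\ne0$ for $U_j(\C)$. By Lemma~\ref{lemma:height}, $w^n\ne0$ for $U(\C)$, where $U=U_1\times U_2$.

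A representation of $-1$ as a sum of $s$ squares in $F$ is a rational map from $U$ to the projective quadric $\Gamma=\{x_0^2+\ldots+x_s^2=0\}$. Resolving its indeterminacy, we get a smooth real variety $U'$
with a proper birational morphism $U'\to U$ and with a morphism $U'\to\Gamma$. The varieties $U$ and $U'$ have no real points, since they are smooth and the field $F$ is not formally real.
Thus $U'(\C)/G\to U(\C)/G$ is a proper map of connected manifolds which has degree one mod $2$. By the Poincar\'e duality it induces an injection in cohomology mod $2$. So $w^n\ne0$ on $U'(\C)/G$.
This class is induced from the manifold $\Gamma(\C)/G$ of dimension $2s-2$. Hence $n\le2s-2$.
\end{proof}

\end{document}
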